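\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
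\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Compact simply connected Lie groups and Finsler metrics of positive flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove that every compact simply connected Lie group admits a Finsler
metric of positive flag curvature, which can be chosen uniformly close to any bi-invariant
metric. In particular, the product of any number of three-spheres is a positively curved
Finsler manifold, and an even dimensional compact connected Lie group admits positive flag
curvature if and only if it is simply connected. We start from a Killing navigation and
deform it by a Hilbert transform along the geodesics. This creates positive curvature except
near finitely many families of short closed geodesics, which we treat by a second
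deformation of magnetic type.
\end{abstract}

\section{Introduction}

A basic problem in Riemannian and Finsler geometry is to decide which closed manifolds admit
positive curvature. Compact Lie groups are a natural test case. Their bi-invariant metrics
are non-negatively curved, but every geodesic lies in a flat torus whose dimension is the
rank. Whether the zero curvature can be removed is an instance of the general Hopf problem
for products and symmetric spaces of higher rank.

It cannot be removed by left invariant Finsler metrics: the rank inequality of \cite{XDHH}
forces the rank to be one. For this reason M.~Xu and S.~Deng \cite{XD} studied the weaker
\emph{(FP) Condition}, which asks for only one flag pole of positive curvature in each
tangent plane. They verified it on the compact non-Abelian groups of rank two, including
$S^3\times S^3$, as a step towards the Hopf problem. Xu \cite{X} extended this to higher
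rank. We show that for simply connected groups the curvature condition need not be weakened,
once invariance is given up.

\begin{theorem}\label{main}
Let $G$ be a compact connected simply connected Lie group of positive dimension, with a
bi-invariant Riemannian metric $|\cdot|$. For any $C>1$, there is a Finsler metric $F$ on
$G$ with positive flag curvature such that $C^{-1}|y|\leq F(x,y)\leq C|y|$.
\end{theorem}

Here Finsler metrics are smooth and strongly convex on $TG\setminus0$, and need not be
reversible. Together with the Synge theorem \cite{BCS}, Theorem \ref{main} gives

\begin{corollary}
\begin{enumerate}
\item[\rm(1)] The groups $\mathrm{SU}(n)$ $(n\geq2)$, $\mathrm{Spin}(n)$ $(n\geq3)$,
$\mathrm{Sp}(n)$, $\mathrm{G}_2$, $\mathrm{F}_4$, $\mathrm{E}_6$, $\mathrm{E}_7$,
$\mathrm{E}_8$, and all their products, admit Finsler metrics of positive flag curvature.
In particular, so does $(S^3)^N$ for every $N\geq1$.
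\item[\rm(2)] A compact connected Lie group of positive even dimension admits a Finsler
metric of positive flag curvature if and only if it is simply connected.
\end{enumerate}
\end{corollary}

The Riemannian Hopf problem has recently seen great progress. Brendle and Hung \cite{BH}
found a positively curved metric on $S^2\times S^2$. Guo, Fang and Lu \cite{GFL} treated
$S^3\times S^3$. Further examples include $S^n\times S^n$ for $2\leq n\leq7$ and $n=15$
\cite{LP,LPW}, and $S^2\times S^3\times S^2$ \cite{LX}. These constructions concern
particular dimensions. We know of no earlier positively curved metric, Riemannian or
Finslerian, on a compact Lie group of rank at least three. Our proof does not use these
results, and it does not produce Riemannian metrics.

The proof has two parts. First, flag curvature is a Schwarzian derivative of the Jacobi
curve \cite{AD,DV}, and it is non-negative when this curve extends suitably to the upper half
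plane. For Riemannian metrics with entire Grauert tubes, this principle is due to Lempert and
Sz\H{o}ke \cite{LS}; see also \cite{Ag}. We preserve the extension property to second order,
up to small errors, by deforming with the Hilbert transform of a vector field along the
geodesic flow. The algebra here is modelled on the Iwasawa factorization for loop groups
\cite{PS}. The curvature becomes the integral of a square, and for a generic vector field it
is positive away from finitely many families of short closed geodesics.

Second, at distance $d$ from these families we only get a lower bound of order $d^3$. There
we couple the momenta of the flat torus to non-commuting components of the moment map. They
act as a magnetic field and contribute the familiar positive quadratic term in the curvature
of a magnetic flow (see \cite{Go}). Where this field degenerates, the geodesics accelerate,
and a quartic term turns the acceleration into positive curvature. Second derivatives along
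a moving family of flats serve a similar purpose in \cite{LP,LX}. As in \cite{XD}, the
starting metric comes from Killing navigation, a device going back to Katok \cite{Ka}.

In Section 2, we express the flag curvature by a Fourier identity. In Section 3, we define
the first deformation and compute its second order effect. In Section 4, we choose the
vector field. In Section 5, we construct the second deformation. In Section 6, we prove
Theorem \ref{main}.

\section{Preliminaries}

Let $n=\dim G$ and $r=\mathrm{rk}\,G$. We assume $r\geq2$, since otherwise $G=S^3$.

\subsection{Flag curvature and test fields}

We work on $T^*G\setminus0$ with $\omega=dp\wedge dx$ and vertical distribution $V$.
Hamiltonians are positively homogeneous of degree one, and cut-off functions of degree zero.
Compactness is understood modulo scaling. For a Hamiltonian $u$, we denote by $X_u$ its vector
field (so $\dot x=\partial u/\partial p$), by $L_u$ the Lie derivative along $X_u$, and by
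$u''$ the Hessian in $p$. We put $\{u_1,u_2\}=X_{u_1}u_2$.

Let $H>0$ be a Hamiltonian with flow $\phi_t$, and let $V'=\kappa^*V$ for a homogeneous
symplectomorphism $\kappa$. A \emph{test field} of $(H,V')$ is a field
$$\ell(t)=d\phi_t(\ell_0+t\ell_1)$$
along an orbit, such that $\ell-\ell^V=O(t^2)$ for some section $\ell^V$ of $V'$. It is
\emph{trivial} if $\ell_0$ and $\ell_1$ are radial. Define
$$Q(\ell)=\mbox{the coefficient of $t^3$ in }\omega(\ell^V(t),\ell(t)).$$
Since $V'$ is Lagrangian, $Q$ does not depend on $\ell^V$. The Liouville form vanishes on
$\ell(t)$, because its value is affine in $t$ and $O(t^2)$. So adding a trivial field does not
change $Q$.

\begin{lemma}\label{criterion}
If $Q(\ell)>0$ for all nontrivial test fields of $(H,\kappa^*V)$, then $H\circ\kappa^{-1}$ is
the dual norm of a Finsler metric of positive flag curvature.
\end{lemma}

\begin{proof}
We may assume $\kappa=\mathrm{id}$. For $\ell_0=0$ and $\ell_1\in V$, we have
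$Q=H''(\ell_1,\ell_1)$. Hence $H$ is dual to a strongly convex Finsler metric. In a parallel
orthonormal frame, the linearized flow on the contact hyperplanes of $\{H=1\}$ is $x'=p$,
$p'=-\mathbf{R}x$, where $\mathbf{R}$ is the Riemann curvature \cite{BCS,DV}. The test field
$\ell=(x,p)$ with $\ell(0)=(0,a)$ and $\ell'(0)=(0,b)$ has $x''(0)=2b$ and
$x'''(0)=2\mathbf{R}a$. Thus $Q=\frac13\langle\mathbf{R}a,a\rangle+|b|^2$, and
$\mathbf{R}>0$.
\end{proof}

\subsection{A Fourier identity}

Let $N$ be a complex Lagrangian complement of $V'$ on which
$\|\xi\|^2=\frac i2\omega(\xi,\bar\xi)$ is non-negative, and let $\Pi$ be the projection onto
$V'$ along $N$. Put $\cF(\ell)=\omega(\Pi\ell,\ell)$. For real $\ell$,
\begin{equation}\label{imF}
\im\cF(\ell)=\|\ell-\Pi\ell\|^2\geq0.
\end{equation}
For a test field, $\cF(t)=\cF(\ell(t))$ satisfies $\im\cF(t)=O(t^4)$ and
$\cF'''(0)=6Q(\ell)$. If $V'=V+O(\ep)$, then replacing $V'$ by $e^{\ep^jL_B}V'$ changes
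$\cF(\ell)$ by
\begin{equation}\label{variation}
\ep^jB''(\Pi\ell,\Pi\ell)+O(\ep^{j+1}).
\end{equation}
For complex $B$, such expressions are formal power series in $\ep$.

For a smooth function $f=O(1+t^2)$, define its \emph{defect} by
$$\cD(f)=\frac16\re f'''(0)-\frac1\pi\,\mathrm{f.p.}\!\int_{\mathbb{R}}\frac{\im f(t)}{t^4}\,dt,$$
where f.p.\ is the Hadamard finite part. When $\cF(t)=O(1+t^2)$, we get
\begin{equation}\label{identity}
Q(\ell)=\frac1\pi\int\frac{\|\ell-\Pi\ell\|^2}{t^4}\,dt+\cD(\cF).
\end{equation}
We say that $e^{i\nu t}$ has frequency $\nu$. One has
$\cD(Ae^{i\nu t})=\frac16(\nu^3-|\nu|^3)\im A$. More generally,
\begin{equation}\label{nodefect}
\cD(f)=0\quad\mbox{if the Fourier transform of $f$ is supported in }[0,\infty).
\end{equation}
Indeed, $f/(t+i)^2$ then extends to a bounded holomorphic function on the upper half plane,
and the residue theorem gives $\mathrm{f.p.}\int f/t^4=\pi if'''(0)/6$.

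\subsection{Killing navigation on a compact Lie group}

Identify $T^*G$ with $G\times\g$ by left translations and the bi-invariant inner product.
For $m=(x,p)$, put $\mu=\Ad(x)p$. Let $T$ be a maximal torus with Lie algebra $\ft$. Since the
Dynkin diagram is a forest, it has $j_0=\lfloor(r-1)/2\rfloor$ pairwise non-adjacent simple
roots $\alpha_1,\dots,\alpha_{j_0}$. Let $\fl$ be the sum of $\ft$ and their root planes. Its
semisimple part is $\mathfrak{su}(2)^{j_0}$. Let $T_L$ be the torus generated by its center.

Choose small vectors $W_L\in\mathrm{Lie}(T_L)$ and $W_R\in\ft$ whose coordinates in rational
bases are jointly independent over $\mathbb{Q}$. Let $\mathbb{E}\subset\mathbb{R}$ be the
$\mathbb{Q}$-span of these coordinates. Our background Hamiltonian is
$$H=H_0(p)+\langle W_L,\mu\rangle+\langle W_R,p\rangle.$$
Here $H_0$ is smooth, $\Ad$-invariant, convex (perhaps not strongly), and $C^1$-close to
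$|p|$. Write $v=\nabla H_0(p)$. Then $v$ commutes with the centralizer of $p$, and
$$x(t)=e^{tW_L}xe^{tv}e^{tW_R},\qquad p(t)=\Ad(e^{-tW_R})p.$$
Along an orbit we use the \emph{moving frame}, i.e., left translation followed by
$\Ad(e^{tW_R})$. In this frame the linearized flow is
\begin{equation}\label{jacobi}
\delta x'=-[v,\delta x]+H_0''\delta p,\qquad\delta p'=0.
\end{equation}

On the set where $p$ is regular, write $x=g_1g_2^{-1}$ and $p=\Ad(g_2)c$, with $c$ in an
open Weyl chamber and $[g_1,g_2]\in(G\times G)/\Delta T$. When weights are applied to $v$, we
identify $v$ with $\nabla H_0(c)$. By convexity, $\alpha(v)\geq0$ for all positive roots
$\alpha$. Let $z=(g_1T,g_2T)$. A tangent vector has components $(Y,\Xi,P)$, where $P=dc$,
$\Xi=dz$, and $Y$ is the $\ft$-part of $g_1^{-1}dg_1-g_2^{-1}dg_2$. Then
$\omega=P\wedge Y+\omega_c$, where $\omega_c$ is a symplectic form on $G/T\times G/T$.

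The torus $\TT=T_L\times T\times T$ acts symplectically on the regular set. Its outer
factors act by left and right translations. Its middle factor acts by $g_1\mapsto g_1e^y$,
which we write as $m\mapsto e^ym$, with generators $\partial_y$. A tensor has \emph{finite
type} if it is a finite sum of weight vectors. The \emph{frequency} of a weight
$(k_L,\lambda,k)$ is the function
$$\nu=k_L(W_L)+\lambda(v)+k(W_R).$$
A tensor of finite type has \emph{non-negative frequencies} if each weight component vanishes
wherever its frequency is negative.

Let $E^{(1)}_\alpha$ and $E^{(2)}_\alpha$ be the left invariant root vectors on the two copies
of $G$, where $[h,E_\alpha]=i\alpha(h)E_\alpha$. With $\alpha$ running through the positive
roots, put
$$V_\infty=\mathrm{span}\{\partial_c,E^{(2)}_\alpha,E^{(1)}_{-\alpha}\},\qquad
N_\infty=\mathrm{span}\{\partial_y,E^{(1)}_\alpha,E^{(2)}_{-\alpha}\}.$$
These are complementary $\TT$-invariant Lagrangian distributions. Since
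$\|E^{(1)}_\alpha\|^2=\|E^{(2)}_{-\alpha}\|^2=\frac12\alpha(c)|E_\alpha|^2$, the form
$\|\cdot\|^2$ is non-negative on $N_\infty$.

\begin{lemma}\label{graph}
Let $B=\sum_{j\geq1}\ep^jB_j$, with each $B_j$ of finite type. Then $e^{L_B}V$ is the graph of
a formal tensor $\Sigma:V_\infty\to N_\infty$. The weights of its $\ep^j$-coefficient are sums
of positive roots $(0,\alpha,0)$ and of weights of $B_{j_1},\dots,B_{j_l}$, where
$j_1+\dots+j_l=j$.
\end{lemma}

\begin{proof}
The distribution $V$ is spanned by $\partial_c$ and the vectors
$E^{(1)}_{\pm\alpha}+E^{(2)}_{\pm\alpha}$. So it is the graph of a tensor whose weights are the
positive roots. Apply $e^{L_B}$ to the projection onto $V$ along $N_\infty$. The tensor
$\Sigma$ is obtained from the blocks of the result by composition and a geometric series, and
all these operations add weights.
\end{proof}

\section{The deformation by a Hilbert transform}

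\subsection{Short closed geodesics}

We call $H_0=R|p|$ \emph{round}. As $G$ is simply connected,
$\{\gamma\in\ft:e^{2\pi\gamma}=1\}$ is the coroot lattice. This lattice contains no nonzero
minuscule coweight. So each nonzero $\gamma$ in it has $\alpha(\gamma)\geq2$ for some root
$\alpha$.

\begin{lemma}\label{closed}
Let $H_0=R|p|$. For all but countably many $R$ near $1$, every closed orbit of $H$ has
$p\in\ft$ regular and $W'=\Ad(x^{-1})W_L\in\ft$. It projects to $xe^{ts\gamma}$, where $\gamma$
is primitive in the coroot lattice and
\begin{equation}\label{special}
v+W_R+W'=s\gamma,\qquad s>0,\quad s\notin\mathbb{E}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_0$ be the period, $a=x^{-1}e^{t_0W_L}x$ and $b=e^{t_0W_R}$. Then $\Ad(b)p=p$ and
$ae^{t_0v}b=1$, so $\Ad(a)$, $\Ad(b)$ and $\ad v$ commute. Except for countably many $t_0$, the
fixed spaces of $\Ad(b)$ and $\Ad(e^{t_0W_L})$ are $\ft$ and $\fl$. For an exceptional $t_0$, the
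eigenvalues of $\ad v$ lie in a countable set, and hence so does $R=|v|$. We discard these $R$.

Now $p\in\ft$ and $a\in T$. So $\Ad(x^{-1})\fl$ contains $\ft$, and its central element $W'$
lies in $\ft$. Finally discard the $R$ for which $s\in\mathbb{E}$ for some pair $(\gamma,W')$.
Then $\alpha(v)\neq0$ for each root $\alpha$, by rational independence.
\end{proof}

Let $\Gamma$ be the set of primitive lattice vectors of length at most a large constant. We
choose this constant so that $\max_\alpha\alpha(v)>(3n+3)s$ in (\ref{special}) whenever
$\gamma\notin\Gamma$. Next we take $W_L$ and $W_R$ so small that
\begin{equation}\label{window}
0<\nu_0:=s-\alpha(W_R)<\alpha(v)\qquad\mbox{if }\gamma\in\Gamma\mbox{ and }\alpha(\gamma)\geq2.
\end{equation}
Then we fix $R$ as in the lemma. The closed orbits with given $W'$ and given
$\gamma\in\Gamma$ form a \emph{short family}. There are finitely many short families. We call
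their values $v=v_0$ and $c=c_0$ \emph{special}, and we call a point $m$ special if its $c$ is.
For $H_0$ close to the round one, these notions are defined by the same equations.

When discussing a short family, we use the chamber containing $v_0$. A weight is \emph{slow}
if its frequency vanishes at $v_0$. By (\ref{special}), this means
\begin{equation}\label{slow}
\lambda(\gamma)=0,\qquad k=\lambda,\qquad k_L(W_L)=\lambda(W').
\end{equation}
So a slow weight is determined by $\lambda$, and these $\lambda$ span
$\fa=\gamma^\perp\subset\ft$. In particular, $\fa$ depends only on $v_0$. The \emph{fast flow}
is the flow of
$$H_f=\langle v_0,c\rangle+\langle W_L,\mu\rangle+\langle W_R,p\rangle.$$
Its closure $\TT_f\subset\TT$ is the common kernel of the slow weights.

\subsection{Admissible vector fields}

Let $Z:G\to\g$ be a vector field whose components are matrix coefficients. We also view it as
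the Hamiltonian
$$Z(x,p)=\langle Z(x),p\rangle=\tr\big(\rho(x)\hat Z(p)\big),$$
where $\rho$ is a real representation and $\hat Z$ is linear. It has finite type. We call $Z$
\emph{admissible} if each of its weights $k$ under right translation satisfies $k(\gamma)\neq0$
for all $\gamma\in\Gamma$. Then $Z$ has no slow weights.

To split $Z$ smoothly into positive and negative frequencies, we flatten $H_0$ where a
frequency changes sign.

\begin{lemma}\label{adapted}
Let $Z$ be real and admissible. There are Hamiltonians $H_0$, with $\nabla H_0$ arbitrarily
close to $Rp/|p|$, having the following properties.
\begin{description}
\item{\rm(1)} Each special $v_0$ satisfies (\ref{special}) and is attained on a single ray
$\mathbb{R}_+c_0$, where the Hessian of $H_0|_\ft$ has rank $r-1$.
\item{\rm(2)} We have $Z=Z_++\overline{Z_+}$, where $Z_+$ is smooth and has non-negative
frequencies. On each $(k_L,k)$-component, $Z_+=\tr(\rho(x)J(p)\hat Z(p))$. Here $J$ is smooth and
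$G$-equivariant, and it equals $1$ on the positive and $0$ on the negative eigenspaces of
$-i\rho(v)+k_L(W_L)+k(W_R)$.
\end{description}
\end{lemma}

We call such an $H_0$ \emph{adapted} to $Z$.

\medskip
\begin{proof}
Consider the affine functions $\nu(v)=\lambda(v)+k_L(W_L)+k(W_R)$ on $\ft$, where $\lambda$ is a
weight of $\rho$ and $(k_L,k)$ is a weight of $Z$. They form a finite Weyl invariant set, and
none vanishes at a special velocity. For small $\delta_0>0$, let $\Phi_0$ be the Legendre
transform of $\frac12|v|^2+\delta_0\sum|\nu(v)|$. Its gradient is continuous, and
$v=\nabla\Phi_0(c)$ means
$$c=v+\delta_0\sum t_\nu\nabla\nu,\qquad|t_\nu|\leq1,\qquad t_\nu=\sgn\nu(v)\mbox{ if }\nu(v)\neq0.$$

We claim that near each point, each $\nu\circ\nabla\Phi_0$ is either non-negative or
non-positive. Otherwise there are $c_j,c_j'\to c$ with $\nu_1(v_j)>0>\nu_1(v_j')$ for some
$\nu_1$. Pass to a subsequence on which all signs are constant and the coefficients converge
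to $t_\nu$ and $t'_\nu$. Then $\sum(t_\nu-t'_\nu)\nabla\nu=0$, and only the $\nu$ with $\nu(v)=0$
contribute. Pairing with $v_j-v$ gives $\sum(t_\nu-t'_\nu)\nu(v_j)=0$. Each term is non-negative
and the $\nu_1$-term is positive, which is a contradiction.

Let $\Phi$ be the convolution of $\Phi_0$ with a radial mollifier of sufficiently small
support. On a large ball it has the same sign property. Near the special points it is
quadratic with Hessian $I$. Put
$$H_0(c)=\min_{t>0}\frac{\Phi(tc)+e_0}{t},$$
where $e_0$ is a regular value of $\langle c,\nabla\Phi\rangle-\Phi$ close to $R^2/2$. On this
level $\Phi''(c,c)>0$. So the minimizer $t$ is unique and smooth, $H_0$ is convex, and
$\nabla H_0(c)=\nabla\Phi(tc)$. Each $s$ in (\ref{special}) is strictly monotone in $e_0$, so
almost every $e_0$ gives (1). The $\Ad$-invariant extension of $H_0$ is smooth on $\g\setminus0$
by \cite{Da}, and convex by Kostant's convexity theorem \cite{Ko}.

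To construct $J$ near $c_1\in\ft\setminus0$, let $G_1$ be the centralizer of $c_1$. Group the
weights $\lambda$ by their restrictions to the center of $\mathrm{Lie}(G_1)$. Within one group,
the functions $\nu\circ\nabla H_0$ have the same average over the Weyl group of $G_1$. Hence near
$c_1$ they are all non-negative or all non-positive. Projection onto the groups of the first
kind commutes with $G_1$. So it extends equivariantly to a neighborhood of the orbit of $c_1$.
Patch these projections by an invariant partition of unity. Finally replace the resulting
$Z_+$ by $\frac12(Z_++\overline{Z-Z_+})$.
\end{proof}

Define the real Hamiltonians
$$u_1=iZ_+-i\overline{Z_+},\qquad b=i\{Z_+,\overline{Z_+}\}.$$
Thus $u_1$ is a Hilbert transform of $Z$ along the flow. Since $X_Z$ preserves $V$, we have
$e^{i\ep L_Z}V=V$. The Campbell--Hausdorff formula then gives, for any $u_2$,
\begin{equation}\label{bch}
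e^{L_{\ep u_1+\ep^2u_2}}V=e^{L_{2i\ep Z_++\ep^2(u_2+ib)}}V+O(\ep^3).
\end{equation}

\subsection{The second order formula}

Let $m=(x,p)$, and let $P\in\g$ commute with $v$. Suppose $[v,E_0]=i\alpha E_0$, where
$E_0\in\g^{\mathbb{C}}$ and $\alpha$ is a positive number. Define $E$ and $E'$ in the same
eigenspace by $[E,p]=E_0$ and $[E',p]+[E,P]=0$. Let $Z^t$ be the pull-back of $Z$ by
$x\mapsto e^{tW_L}xe^{tW_R}$. With $E$ and $E'$ acting as left invariant derivatives, put
$$f_{Z,P}(t)=\langle(EZ^t)(xe^{tv}),P\rangle+\langle(E'Z^t)(xe^{tv}),p\rangle.$$
This is a finite sum of exponentials. By a \emph{pair} $(m,P)$ we always mean one with
$[v,P]=0$ and $P\notin\mathbb{R}p$. We say that $Z$ \emph{detects} the pair if, for some $E_0$,
the function $f_{Z,P}$ has a frequency in $(0,\alpha)$. A \emph{filter} is a Schwartz function
whose Fourier transform has compact support in $(0,\alpha)$.

A test field of $(H,V)$ is \emph{null} if it lies in $V$ for all $t$. In the moving frame it
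is then $\delta p=P_0+tP_1$, and (\ref{jacobi}) gives $[v,H_0''P_1]=0$ and
$2H_0''P_1+[v,H_0''P_0]=0$. Since $\ad v$ is skew and $[H_0''P,p]=[P,v]$, it follows that
\begin{equation}\label{null}
H_0''P_1=0,\qquad[v,P_0]=[v,P_1]=0.
\end{equation}
We normalize null fields by $P_0,P_1\perp p$ and $|P_0|^2+|P_1|^2=1$.

Let $\kappa_\ep$ be a smooth family of homogeneous symplectomorphisms, defined near a level set
of $c$, with $\kappa_\ep^*=e^{L_{\ep u_1+\ep^2u_2}}+O(\ep^3)$. Along the orbit of $m$ we use the
complement $N=d\phi_t(N_m)$, where $N_m$ is a fixed smooth field of Lagrangians on which
$\|\cdot\|^2$ is positive definite. The \emph{gain} of a null field $\ell$ is
$$\cG(\ell)=\inf\ \liminf_{\ep\to0}\frac1{\pi\ep^2}\int\frac{\|\ell_\ep-\Pi\ell_\ep\|^2}{t^4}\,dt.$$
The infimum is over all $u_2$, all such families $\kappa_\ep$, and all sequences of test fields
$\ell_\ep\to\ell$ of $(H,\kappa_\ep^*V)$. Their base points are allowed to vary.

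\begin{lemma}\label{second}
Let $H_0$ be adapted to $Z$. Suppose that test fields $\ell_\ep$ of $(H,\kappa_\ep^*V)$ converge
to $\ell$ as $\ep\to0$, and that $Q(\ell_\ep)\leq0$. Then $\ell$ is null, and
$$\cG(\ell)+\cD\big((u_2+ib)''(\ell,\ell)\big)\leq0.$$
\end{lemma}

\begin{proof}
Pull $\Pi$ back to the base point. The distribution $\kappa_\ep^*V$ is a graph
$\delta x=S_\ep\delta p$. The flow (\ref{jacobi}) acts isometrically on $\{\delta p=0\}$ and on the
quotient by it. So the pulled back distribution is the image of $\phi_t^*V$ under a map
$I+O(\ep)$, whose $\ep$-derivatives are bounded uniformly in $t$. Real Lagrangians are uniformly
transversal to $N_m$. Hence $\Pi$ has a Taylor expansion in $\ep$ with coefficients and
remainder bounded uniformly in $m$ and $t$. The coefficients $\Pi_j$ belonging to
$e^{L_{2i\ep Z_+}}V$ are bounded for the same reason.

We claim that the Fourier transform of each $\Pi_j$ is supported in $[0,\infty)$. By
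continuity we may assume $p$ regular. Then $\phi_t^*V$ is spanned by
$$\partial_c-tH_0''\partial_y,\qquad E_\alpha^{(2)}+e^{i\alpha(v)t}E_\alpha^{(1)},\qquad
E_{-\alpha}^{(1)}+e^{i\alpha(v)t}E_{-\alpha}^{(2)}.$$
For $\im t\geq0$, the form $\|\cdot\|^2$ is non-positive on this space, so the space remains
uniformly transversal to $N_m$. By Lemma \ref{graph}, the higher coefficients of this frame
are exponential polynomials with non-negative frequencies. So $\Pi_j$ is holomorphic and of
polynomial growth on the upper half plane, which proves the claim.

For $\ep=0$, (\ref{identity}) and (\ref{nodefect}) now show that $\ell$ is null. By
(\ref{variation}), (\ref{nodefect}) and (\ref{bch}), the defect for $\ell_\ep$ is
$$\ep^2\cD\big((u_2+ib)''(\Pi_0\ell_\ep,\Pi_0\ell_\ep)\big)+O(\ep^3).$$
Divide (\ref{identity}) by $\ep^2$ and use dominated convergence.
\end{proof}

\begin{lemma}\label{gain}
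For each $E_0$ and each filter $\varphi$, there is $c>0$ such that
$$\cG(\ell)\geq c\int\big|\varphi*(f_{Z,P_0}+tf_{Z,P_1})\big|^2\frac{dt}{1+t^4}.$$
The same $c$ works for all $Z$, all adapted $H_0$, and all nearby $(m,v)$, if $E_0$ is replaced
by its projection to the nearby eigenspaces of $\ad v$.
\end{lemma}

\begin{proof}
The vectors $\ell_\ep$ and $\ell_\ep-\Pi\ell_\ep$ have the same value of
$\delta x-S_\ep\delta p$. On the eigenspaces in question, $\ad v$ is invertible and
$H_0''=(\ad v)(\ad p)^{-1}$. So there the solutions of (\ref{jacobi}) are uniformly bounded, and
$$|\langle\delta x-S_\ep\delta p,E_0\rangle|\leq C\|\ell_\ep-\Pi\ell_\ep\|.$$
For $\ell_\ep$, the frequencies of $\langle\delta x,E_0\rangle$ are $0$ or close to $\alpha$, so
$\varphi$ annihilates this function. Convolution with $\varphi$ is bounded on
$L^2(dt/(1+t^4))$, and $S_\ep=-\ep u_1''+O(\ep^2)$. By Fatou's lemma, it remains to show that
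$u_1''(P,E_0)$ and $-2if_{Z,P}$ have the same components of frequency in $(0,\alpha)$.

Put $p_s=p+sP$, and define $E_s$ by $[E_s,p_s]=E_0$. By equivariance, the derivative of $u_1$ at
$p_s$ in the direction $E_0$ is, on each $(k_L,k)$-component,
$$\tr\Big(\rho(x)\big(2i[\rho(E_s),J(p_s)]\hat Z(p_s)+i(2J(p_s)-1)\hat Z(E_0)\big)\Big).$$
As $p_s$ commutes with $v$, the matrix $J(p_s)$ preserves the eigenspaces of $\rho(v)$. For small
$s$ and $0<\nu<\alpha$, it is $1$ at frequency $\nu$ and $0$ at frequency $\nu-\alpha$. So at
frequency $\nu$ the inner expression is $-2i\rho(E_s)\hat Z(p_s)+i\hat Z(E_0)$. Now differentiate
in $s$.
\end{proof}

In particular, the gain is positive over any point at which $Z$ detects all pairs. On a compact
set of such points it has a positive lower bound, which persists under small changes of $Z$ in
$C^1$ and of $\nabla H_0$ in $C^0$. Thus detection for the round $H_0$ gives a uniform gain for
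all adapted $H_0$ close to it.

\section{Positive curvature away from the short closed geodesics}

\subsection{The choice of the vector field}

We use the following consequence of Sard's theorem. Consider a smooth family of linear maps
from a finite dimensional space $\mathcal{Z}$ of vector fields, with at most $3n$ parameters and
with rank greater than $3n$ everywhere. Then in any translate of $\mathcal{Z}$ on which the maps
are defined, almost every field is annihilated by none of them. The same holds for finitely
many such families. Ranks may be computed after complexification.

Suppose $p\in\ft$ is regular, $P\in\ft$, $W'=\Ad(x^{-1})W_L\in\ft$, and $E$ is a root vector for
$\alpha$. If $Z$ has right weight $k$, then
\begin{equation}\label{torusdata}
\begin{gathered}
f_{Z,P}(t)=e^{i\nu t}\Big\langle EZ(x),P-\frac{\alpha(P)}{\alpha(p)}p\Big\rangle,\\
\nu=(k+\alpha)(v+W_R+W')-\alpha(W_R).
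\end{gathered}
\end{equation}
For each $k$ the coefficient is nonzero for some $Z$, since $E$ is transversal to $xT$ and matrix
coefficients are dense in $C^\infty(G)$.

\begin{lemma}\label{rank}
Let $H_0$ be round, and let $(m,P)$ be a pair with $m$ outside the short families. Then there are
$E_0$ and filters $\varphi_1,\dots,\varphi_{3n+1}$ such that the functionals
$Z\mapsto(\varphi_j*f_{Z,P})(0)$ are independent on complex admissible fields.
\end{lemma}

\begin{proof}
Suppose the orbit is closed, with direction $\gamma\notin\Gamma$. Every integer is $k(\gamma)$
for some weight $k$ which vanishes on no element of $\Gamma$. So the frequencies in
(\ref{torusdata}) fill a progression with difference $s$. By the choice of $\Gamma$, more than
$3n$ of them lie in $(0,\alpha(v))$ for a suitable root $\alpha$.

Suppose the orbit is not closed, and take any $E_0\neq0$. It suffices to show that each filter
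$\varphi\neq0$ gives a nonzero functional. Let $\mathcal{L}$ be the product of the Lie derivatives
along the left invariant fields $\gamma\in\Gamma$. It maps matrix coefficient fields to
admissible fields. So by density we only need a smooth field $Z'$ with
$(\varphi*f_{\mathcal{L}Z',P})(0)\neq0$.

This number is the integral along the geodesic $x(t)$ of a differential operator of order
$l=|\Gamma|+1$ applied to $Z'$. At a conormal vector $\xi$ of the curve, the principal symbol is
$$\varphi(-t)\prod_{\gamma\in\Gamma}\xi(\gamma)\cdot\big(\xi(E_t)P_t+\xi(E'_t)p_t\big),$$
where the subscript $t$ means $\Ad(e^{-tW_R})$. The curve is analytic and not closed, so it is
tangent to some $\gamma\in\Gamma$ only at isolated times. Also $\re E$ and $\im E$ are
independent, as are $P$ and $p$. Hence the symbol is nonzero on a short arc.

In tubular coordinates $(t,y)$ around this arc, take $Z'=\delta^la(t)g(y/\delta)$. Here $a$ and
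$g$ have compact support, and $g$ is a vector valued homogeneous polynomial of degree $l$ near
$0$. For suitable $a$ and $g$, the contribution of the arc has a nonzero limit as $\delta\to0$.
An analytic immersed curve which is not closed cannot retrace an arc, so the rest of the geodesic
meets our arc at only countably many times. Its contribution tends to $0$ by dominated
convergence.
\end{proof}

Near a special $c_0$, the function $Z_+$ is the sum of the components of $Z$ whose frequency at
$v_0$ is positive. So there $b$ is given by a fixed quadratic expression in $Z$. Let
$b^{\rm sl}$ be the sum of its components of nonzero slow weight. Write
$$b^{\rm sl}=b^{\rm lin}+b^{\rm rem},$$
where $b^{\rm lin}$ is the first order Taylor polynomial in $c$ at $c_0$. By homogeneity it is
linear in $c$.

\begin{proposition}\label{choice}
There exist a real admissible $Z$, an adapted $H_0$, a compact $\TT$-invariant set $\cN$ of special
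points, and a $\TT$-invariant cut-off function $\beta$, equal to $1$ near $\cN$ and supported near
the short families, with the following properties.
\begin{description}
\item{\rm(1)} $Z$ detects every pair $(m,P)$ with $m\notin\cN$. Moreover $\cG\geq c\,d^3$ for some
$c>0$, where $d$ is the distance from $v$ to the special velocities.
\item{\rm(2)} For $m\in\cN$ and $P,\xi\in\fa\setminus0$, the field $Z$ detects $(e^{t\xi}m,P)$ for
some $t$.
\item{\rm(3)} $|\cD(i(\beta b^{\rm lin})''(\ell,\ell))|\leq\frac12\cG(\ell)$ for all null fields
$\ell$.
\item{\rm(4)} On $\cN$, $\mu$ has a nonzero component in each $\mathfrak{su}(2)$-factor of $\fl$.
\end{description}
\end{proposition}

\begin{proof}
In the first three steps $H_0$ is round.

\textbf{Step 1}\quad We construct a field $Z_1$ which has $b^{\rm sl}=0$ and detects all pairs on a
shell around each short family.

Fix a family and a root $\alpha$ with $\alpha(\gamma)\geq2$. Choose a weight $k_0$ with
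$(k_0+\alpha)(\gamma)=1$. Choose weights $k_1,\dots,k_r$, vanishing on no element of $\Gamma$, such
that the cone $\{k_1,\dots,k_r\geq0\}$ is a narrow neighborhood of $\mathbb{R}_+\gamma$. For each
$i$, take $3n+1$ weights $k=k_0+jk_i$, and do this for every family. Choosing the integers $j$
successively large, we can arrange that for each $\gamma'\in\Gamma$ all the numbers
$\pm k(\gamma')$ are distinct.

For small $\tau_0>0$, the inequalities $k_i(v+W_R+W')\geq\tau_0$ define a small neighborhood
$\Delta$ of $v_0$ in the sphere $|v|=R$ of $\ft$. On its $i$-th face, the weights $k_0+jk_i$ give
distinct frequencies in (\ref{torusdata}). These are close to $\nu_0$, so they lie in
$(0,\alpha(v))$ by (\ref{window}). Hence some real field $Z_1$ with right weights $\pm k$ detects
all pairs having the flags $z$ of the family and $v\in\partial\Delta$. By (\ref{slow}) and the
distinctness of the numbers $\pm k(\gamma)$, its $b^{\rm sl}$ is zero.

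Near each family put $\beta=\beta_1(c)\beta_2(z)$. Here $\beta_1=1$ near $c_0$, and $d\beta_1$ is
supported close to $\partial\Delta$. The $\TT$-invariant function $\beta_2$ equals $1$ near the flags
of the family and has support close to them. The supports for different families may be taken
disjoint, and $v$ is regular on them. So by (\ref{null}), $(\beta b^{\rm lin})''(\ell,\ell)$
involves only $c$-derivatives, and it vanishes outside the support of $\beta_2\,d\beta_1$. On that
support the gain is bounded below. Thus (3) holds for all $Z$ close to $Z_1$ in any given finite
dimensional space, and all adapted $H_0$ close to the round one.

\textbf{Step 2}\quad For each short family, choose a filter $\varphi$ which isolates $\nu_0$ among the
frequencies $\nu_0+s\mathbb{Z}$. Put $D(m,P)=(\varphi*f_{Z,P})(0)$, using a unit root vector for
$\alpha$. On the family, $|D|$ is $\TT_f$-invariant. Let $\xi\in\ft$ be a unit vector making an angle
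of at least $\pi/4$ with $\pm\gamma$. By (\ref{torusdata}), the function $t\mapsto D(e^{t\xi}m,P)$ has
frequencies $(k+\alpha)(\xi)$, where $(k+\alpha)(\gamma)=1$. Since $k(\gamma)=1-\alpha(\gamma)\neq0$,
admissible fields produce infinitely many such frequencies.

So after a small perturbation of $Z_1$, none of these functions of $t$ vanishes identically. By
compactness there are $S,c>0$ and a compact $\TT$-invariant neighborhood $\cN'$ of the short
families on which
\begin{equation}\label{lines}
\int_{-S}^S\min_{g\in\TT_f}|D(ge^{t\xi}m,P)|^2\,dt\geq c
\end{equation}
for all such $\xi$ and all unit $P\perp p$. We take $\cN'$ so small that $\beta=1$ near it and (4)
holds on it. The latter is possible because $\mu$ is a regular element of $\fl$ on the short families.

\textbf{Step 3}\quad By Lemma \ref{rank}, a still smaller perturbation gives a field $Z$ which detects
all pairs over the closure of the complement of $\cN'$.

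\textbf{Step 4}\quad Choose an adapted $H_0$ so close to the round one that these conclusions
persist. Let $\cN$ be the set of special points in $\cN'$. Then (2) follows from (\ref{lines}).

On $\cN'$, the flow $\phi_t$ is the fast flow composed with $e^{t(v-v_0)}$. By convexity, $v-v_0$ is
orthogonal to a vector between $c$ and $c_0$, so its direction is allowed in (\ref{lines}). Thus $Z$
detects all pairs over $\cN'\setminus\cN$. Near $c_0$, null fields have $P_1=0$, and Lemma \ref{gain}
and (\ref{lines}) give
$$\cG\geq c\int_{|t|\leq S/d}|D(\phi_tm,P_0)|^2\frac{dt}{1+t^4}\geq c'd^3$$
on $\cN'$. Elsewhere the gain is bounded below by compactness. This proves (1).
\end{proof}

From now on $Z$, $H_0$, $\cN$ and $\beta$ are fixed.

\subsection{The second order correction}

Let $\sigma$ be a smooth odd function with $|\sigma|\leq1$, vanishing near $0$ and equal to $1$ on
$[1,\infty)$. For $\theta>0$, let $\mathcal{H}_\theta$ multiply each weight component by
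$i\sigma(\nu/\theta)$. The function $b$ is a finite sum of terms $\tr(\rho'(x)f(p))$ with $f$ smooth.
On such a term of weight $(k_L,k)$, the operator $\mathcal{H}_\theta$ multiplies $f$ by a smooth
function of the Hermitian matrix $-i\rho'(v)+k_L(W_L)+k(W_R)$. So $\mathcal{H}_\theta b$ is smooth
also at singular $p$.

Near a special $c_0$, we work on the level $c-c_0\in\fa$ and extend Hamiltonians by homogeneity. There
$$H=H_f+h(c-c_0),$$
where $h(0)=0$, $\nabla h(0)=0$, and the Hessian $\sG_0$ of $h$ at $0$ is positive definite. A slow
weight $\lambda$ has frequency $\lambda(\nabla h)$, and $|\nabla h|$ is comparable to $d$. Let
$\beta'=\beta_0\beta$, where $\beta_0(c)$ equals $1$ near $c_0$ and has very small support. Define
$u_2=u_2^f+u^s$ by
\begin{equation}\label{u2}
u_2^f=\mathcal{H}_\theta(b-\beta b^{\rm lin}-\beta'b^{\rm rem}),\qquad
u^s=\beta'\sum_\lambda i\sigma\Big(\frac{\lambda(\nabla h)}{\theta|\nabla h|}\Big)b^{\rm rem}_\lambda,
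\end{equation}
summing the local terms over the special values. Both functions are real. The first is smooth, and the
second is smooth at non-special points.

\begin{proposition}\label{outer}
If $\theta$ is small enough, then $\cG(\ell)+\cD((u_2+ib)''(\ell,\ell))>0$ for every normalized null
field $\ell$ at a non-special point.
\end{proposition}

\begin{proof}
We have
$$u_2+ib=(\mathcal{H}_\theta+i)(b-\beta b^{\rm lin}-\beta'b^{\rm rem})
+(u^s+i\beta'b^{\rm rem})+i\beta b^{\rm lin}.$$
Since $P_0$ and $P_1$ commute with $v$, the Hessian of the first summand along $\ell$ has frequencies at
least $-\theta$. By (\ref{null}), $\partial_{P_1}v=0$. Also $\partial_{P_1}^2v=0$, because the
non-negative function $H_0''(P_1,P_1)$ vanishes at $p$. So the coefficient of $t^je^{i\nu t}$ in this
Hessian is $O(\theta^{j-2})$ for $j=0,1,2$. As $\cD(At^je^{i\nu t})=O(|A|\theta^{3-j})$ for
$\nu\geq-\theta$, the defect is $O(\theta)$.

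This defect is zero on a neighborhood of $\cN$ independent of small $\theta$. Indeed, on such a
neighborhood $\beta=\beta'=1$, and all remaining nonzero weights have $|\nu|>\theta$. Outside it the gain
is bounded below.

The second summand has Hessian $O(\theta^{-2})$, since $b^{\rm rem}$ vanishes to second order at $c_0$.
Its frequencies are at least $-C\theta d$, and $P_1=0$ on its support. So its defect is $O(\theta d^3)$.
Now apply (1) and (3) of Proposition \ref{choice}.
\end{proof}

\section{A key technique for the short closed geodesics}

Fix a special $c_0$. The constructions below take place in a small neighborhood of $\{c=c_0\}$, and are
made for each special value.

\subsection{A normal form}

We continue (\ref{bch}) to higher order, using the frequencies at $v_0$. Near $c_0$, the function $Z_+$
has only positive frequencies. The function $u_2^f+ib$ has non-negative frequencies, and its part of
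frequency zero is $ib^0$, where $b^0$ is the $\TT_f$-average of $b$. At order $j$, the
Campbell--Hausdorff formula gives $u_j+C_j$, where $C_j$ is of finite type and depends only on the
earlier terms. For $3\leq j\leq8$, let $u_j$ be $-2$ times the real part of the negative frequency part of
$C_j$. Cut these $u_j$ off away from the special values, and let $\kappa^f$ be the time one map of
$$\ep u_1+\ep^2u_2^f+\ep^3u_3+\dots+\ep^8u_8.$$

Let $\cF^f$ be the quadratic form defined by $(\kappa^f)^*V$ and $N_\infty$. By Lemma \ref{graph}, near
$c_0$,
\begin{equation}\label{fastexp}
\cF^f=\cF_0+\sum_{\nu>0}\cF_\nu+O(\ep^9)
\end{equation}
with all derivatives. Here $\cF_0$ is the $\TT_f$-average of $\cF^f$, the sum is finite, and $\cF_\nu$ has
finite type and frequency $\nu$ under the fast flow. Every term of Lemma \ref{graph} that contains a weight
of $Z_+$ has positive frequency. So by (\ref{variation}), with $M=(\Xi,P)$,
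\begin{equation}\label{F0}
\cF_0=\langle Y,P\rangle+i|\Xi|_c^2+\ep^2\mathcal{S}(M,M),\qquad
\mathcal{S}(P,P)=i\cP(P,P)+O(\ep).
\end{equation}
Here $|\cdot|_c$ is a metric on $G/T\times G/T$, the form $\mathcal{S}$ is smooth in $\ep$ and in the base
point, and $\cP=\partial_c^2b^0$.

By (\ref{imF}), $\im\cF_0\geq0$, and $\cP(P,P)$ is the $\TT_f$-average of a positive definite expression in
the root components of $u_1''P$. So $\cP\geq0$. By the proof of Lemma \ref{gain}, at special points
\begin{equation}\label{Pdetect}
\cP_m(P,P)>0\quad\mbox{whenever $Z$ detects }(m,P).
\end{equation}
By Proposition \ref{choice}(2) and compactness, there is $c_1>0$, independent of $\theta$, such that
\begin{equation}\label{c1}
\frac6\pi\int\cP_{e^{t\xi}m}(P,P)\frac{dt}{t^4}\geq c_1
\qquad\mbox{for $m\in\cN$ and unit $P,\xi\in\fa$}.
\end{equation}

\subsection{The magnetic deformation}

Since $2j_0\leq\dim\fa$, there is a linear map $\g\to\fa$ which is injective on the sum of the root planes
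of $\fl$ and zero on its orthogonal complement. Let $\Psi$ be its value on $\mu$, and let
$\Theta=\langle\alpha_1+\dots+\alpha_{j_0},\mu\rangle$. The flow of $\Theta$ rotates each of these planes,
so $\{\Theta,\Psi\}$ vanishes only where $\Psi$ does.

Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let
$\delta,\vartheta,A,a_1,a$ be positive constants, and $U$ a smooth $\TT_f$-invariant function, all to be
chosen. Put
\begin{gather*}
\zeta=\delta\ep^2,\qquad\chi_\ep=\chi(|c-c_0|/\ep),\qquad q=c-c_0+\zeta\chi_\ep\Psi,\\
h_\zeta(q)=h(q)+A\zeta^{-2}|q|^4\chi\Big(\frac{|q|}{a_1\zeta}\Big),\qquad
\psi=h_\zeta(q)+\chi_\ep(\vartheta\zeta^2\Theta+\zeta^4U).
\end{gather*}
We always take $Aa_1^2$ so small that $D^2h_\zeta\geq\frac12\sG_0$ and $|q||D^3h_\zeta|\leq1$ near $0$.
Define
$$H_\ep=H_f+\psi.$$
This agrees with $H$ for $|c-c_0|\geq2\ep$, so it extends to a global positive Hamiltonian.

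We also smooth $u^s$. By Taylor's formula, $b^{\rm rem}_\lambda=\mathcal{R}_\lambda(c-c_0,c-c_0)$, where
$\mathcal{R}_\lambda$ is a smooth form of weight $\lambda$ with $2\mathcal{R}_\lambda=\cP_\lambda$ at $c_0$.
Put
$$u^s_\ep=\Big(1-\chi\Big(\frac{|q|}{a\zeta}\Big)\Big)\beta'\sum_\lambda
i\sigma\Big(\frac{\lambda(\nabla h_\zeta(q))}{\theta|\nabla h_\zeta(q)|}\Big)\mathcal{R}_\lambda(q,q).$$
This is smooth, and equals $u^s$ for $|c-c_0|\geq2\ep$. Let $\kappa^s$ be the time one map of
$\ep^2u_\ep^s$, and put $\kappa_\ep=\kappa^f\circ\kappa^s$. The metric of Theorem \ref{main} will be dual to
$H_\ep\circ\kappa_\ep^{-1}$.

Both $\psi$ and $u^s_\ep$ are $\TT_f$-invariant. So their flows commute with the fast flow and preserve
$\langle\gamma,c\rangle$. We may therefore take $P\in\fa$ and consider $Y$ modulo $\gamma$.

\subsection{The slow flow}

In the rest of the paper, $o(\cdot)$ refers to a sequence with $\ep\to0$ and $c\to c_0$, all other constants
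being fixed. At the initial point put
$$\tau=|q|+\zeta,\qquad\eta=\zeta\tau,\qquad\Lambda=\ep^2\tau^3.$$
The expected size of the curvature is $\Lambda$. We have
\begin{equation}\label{scales}
\eta^2\leq\delta\Lambda,\qquad\ep^4\tau^2\leq\Lambda/\delta,\qquad\ep^9=o(\Lambda).
\end{equation}
Estimates along orbits are for $|t|\leq2/\ep$, and may contain a factor polynomial in $t$. Along the flow
$\phi_t^\psi$ of $\psi$, Hamilton's equations give
\begin{equation}\label{base}
\dot y=\nabla h_\zeta(q)+o(\tau),\qquad\dot z=O(\eta),\qquad\dot c=O(\zeta^4),\qquad\dot q=O(\zeta\eta),
\end{equation}
where $\dot y$ denotes the $Y$-component of $X_\psi$. In particular $\tau$ changes only by a factor $1+o(1)$,
and $\ddot y,\ddot z=o(\tau^2)$.

Let $\cA$ be the matrix of the linearized flow in the components $(Y,\Xi,P)$, using local coordinates for
$z$. Apart from the $U$-term, $\psi$ depends only on $(c,z)$, and
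$\partial_c^j\partial_z^l\psi=O(\zeta\tau^{1-j})$ for $l\geq1$. Hence
\begin{equation}\label{matrix}
\cA=\begin{pmatrix}0&\sB&\sG\\0&\sD&\sC\\0&0&0\end{pmatrix}+\cA_U,\qquad
\begin{array}{l}\sG=D^2h_\zeta(q)+o(1),\\ \sB,\sC=O(\zeta),\quad\sD=O(\eta).\end{array}
\end{equation}
Each time derivative of the first matrix gains a factor $\eta$. The contribution $\cA_U$ of $U$ is
$O(\eta^2)$, and each time derivative of it gains a factor $\tau$. Its entry from $Y$ to $P$ is
$-\zeta^4\chi_\ep\partial_y^2U$.

\begin{lemma}\label{ode}
Let $(Y,\Xi,P)(t)=d\phi_t^\psi(\ell_0+t\ell_1)$. Denote its components and their first derivatives at $t=0$
by subscripts $0$ and $1$. Assume that they are bounded and that $Y_0,Y_1=o(1)$. Put $\se=|\Xi_1|+|P_1|$.
Then
\begin{align*}
M'&=O(\se+\zeta\eta),&M''&=O(\zeta(\eta+\se)),&M''',M^{(4)}&=o(\eta^2+\se^2),\\
Y'&=o(1)+O(\se),&Y''&=O(\eta+\se),&Y''',Y^{(4)}&=O(\eta^2+\eta\se),
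\end{align*}
and all derivatives of order $j\geq2$ are $O(\tau^{j-2})$. Moreover
$\langle Y,P\rangle'''(0)=\cK+o(\eta^2+\se^2)$, where
\begin{align*}
\cK={}&6\langle\sG P_1,P_1\rangle+3\langle(\sG'-\sB\sC)P_0,P_1\rangle
+3\langle(\sG'+\sB\sC)P_1,P_0\rangle\\
&+\big\langle(\sG''+\sB\sC'-\sB'\sC-2\sB\sD\sC)P_0,P_0\big\rangle
+2\zeta^4\chi_\ep\partial_y^2U(\sG P_0,\sG P_0),
\end{align*}
and primes denote time derivatives. If $|P_0|\leq1$, then
\begin{equation}\label{Klower}
\cK\geq c|P_1|^2-C_1\eta^2,
\end{equation}
with $c,C_1>0$ independent of $\delta$ and $a$.
\end{lemma}

\begin{proof}
The field $\ell=(Y,\Xi,P)$ solves $(\partial_t-\cA)^2\ell=0$. Since $\zeta|t|=o(1)$, (\ref{matrix}) shows that
it grows at most quadratically. Also
\begin{align*}
\ell''&=2\cA\ell'+(\cA'-\cA^2)\ell,\\
\ell'''&=3(\cA'+\cA^2)\ell'+(\cA''+\cA\cA'-\cA'\cA-2\cA^3)\ell.
\end{align*}
Substituting (\ref{matrix}), and differentiating once more, gives the displayed bounds. For the higher
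derivatives, use the variables $(\tau Y,\Xi,P)$, in which $\cA^{(j)}=O(\tau^{j+1})$. Finally,
$P'',P'''=O(\eta^2)$ and $Y_0,Y_1=o(1)$. So up to $o(\eta^2)$,
$\langle Y,P\rangle'''(0)$ equals $\langle Y''',P_0\rangle+3\langle Y'',P_1\rangle$. The $Y$-rows of the two
formulas above now give $\cK$.
\end{proof}

The next lemma supplies positive curvature where the Hilbert transform does not. Put
$$\mathcal{Z}_0=\{(m,P):m\in\cN,\ P\in\fa,\ |P|=1,\ \cP_m(P,P)=0\}.$$

\begin{lemma}\label{trap}
We can choose $U,\vartheta,A,a_1$ and $a_0,c_2>0$, independently of $\delta$ and $a$, with the following
property. If $|q|\leq a_0\zeta$ and $(m,P_0)$ converges to a point of $\mathcal{Z}_0$, then
$\cK\geq(c_2-o(1))\zeta^4$.
\end{lemma}

\begin{proof}
Write $P_1=\zeta^2\tilde P$. For bounded $q/\zeta$, the quantity $\zeta^{-4}\cK$ has a limit which is continuous
in $(q/\zeta,m,P_0)$ and is a quadratic polynomial in $\tilde P$ with positive definite leading part. By
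compactness, it suffices to make this limit positive at $q/\zeta=0$.

There $\sG=\sG_0+o(1)$, $\sG'=o(\zeta^2)$, and $\dot q=\vartheta\zeta^3\{\Theta,\Psi\}+o(\zeta^3)$. Let
$\Pi_c$ be the Poisson tensor of $\omega_c$. To leading order,
$$\sB=\zeta\sG_0\,d\Psi,\qquad\sC=\zeta\Pi_c\,d\Psi^*\sG_0,\qquad
\sD=\zeta^2\Pi_c\,d\Psi^*\sG_0\,d\Psi+O(\vartheta\zeta^2),$$
and $\sB',\sC'=O(\vartheta\zeta^3)$. Put $\Omega=d\Psi\,\Pi_c\,d\Psi^*\sG_0$. It is skew for $\sG_0$, and
$\Omega\sG_0^{-1}$ is, up to sign, the matrix of Poisson brackets of the components of $\Psi$. The quartic term
gives
$$\langle\sG''P_0,P_0\rangle\geq8A\zeta^{-2}|\dot q|^2|P_0|^2-o(\zeta^4).$$
So the limit of $\zeta^{-4}\cK$ is at least
\begin{equation}\label{magnetic}
6\big|\tilde P-\tfrac12\Omega P_0\big|_{\sG_0}^2+\tfrac12|\Omega P_0|_{\sG_0}^2
+2\partial_y^2U(\sG_0P_0,\sG_0P_0)+8A\vartheta^2|\{\Theta,\Psi\}|^2-C\vartheta,
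\end{equation}
where $C$ is independent of $A$ and $\vartheta$.

Consider first the part of $\mathcal{Z}_0$ where $\Psi=0$. By Proposition \ref{choice}(4), each
$\langle\alpha_i,\mu\rangle$ is nonzero there. So the bracket matrix has rank $2j_0$, and its kernel is the
orthogonal complement of the image of $\Psi$. If $\dim\fa$ is even, then $\Omega P_0\neq0$, and we take $U=0$.

If $\dim\fa$ is odd, this kernel is a fixed line $\mathbb{R}\xi$. At $c=c_0$ put
$f=\cP(\sG_0^{-1}\xi,\sG_0^{-1}\xi)$, and let $\bar f$ be its mean along $e^{t\xi}$. Since $f$ has finite type,
we can solve $\partial_y^2U_0(\xi,\xi)=\bar f-f$ by a $\TT_f$-invariant function $U_0$. Where $\Omega P_0=0$, we
have $f=0$, while $\bar f>0$ by (\ref{c1}). So for $U$ a small positive multiple of $U_0$, the second and third
terms of (\ref{magnetic}) have positive sum on $\mathcal{Z}_0\cap\{\Psi=0\}$.

In both cases, choose $\vartheta$ so small that (\ref{magnetic}), without its fourth term, is positive near
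$\mathcal{Z}_0\cap\{\Psi=0\}$. On the rest of $\mathcal{Z}_0$, the function $|\{\Theta,\Psi\}|$ is bounded below.
Choose $A$ large enough to make (\ref{magnetic}) positive there, and then choose $a_1$ small.
\end{proof}

\section{Proof of Theorem \ref{main}}

We choose $\theta$ first, then the constants of Lemma \ref{trap}, then $\delta$, and then $a$. Besides
Proposition \ref{outer}, the required smallness conditions appear in Step 4 below. We claim that for all small
$\ep$, every nontrivial test field of $(H_\ep,\kappa_\ep^*V)$ has $Q>0$.

Assume to the contrary that there are nontrivial test fields with $Q\leq0$ for a sequence $\ep\to0$. We may
assume that their base points converge to a point $m$. Suppose $m$ is not special. Then near its level of $c$ we
eventually have $H_\ep=H$ and $\kappa_\ep^*=e^{L_{\ep u_1+\ep^2u_2}}+O(\ep^3)$. After normalizing the fields, Lemma
\ref{second} contradicts Proposition \ref{outer}. So $m$ lies over a special $c_0$.

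Adding trivial fields, we make $P\in\fa$. Each test field is the image under the fast flow of
$\ell(t)=d\phi_t^\psi(\ell_0+t\ell_1)=(Y,\Xi,P)$. We normalize $|\ell(0)|^2+|\ell'(0)|^2=1$. On $\kappa_\ep^*V$ the
component $Y$ is $O(\ep)$, and so is its derivative along the flow. Thus $Y_0,Y_1=O(\ep)$, and Lemma \ref{ode}
applies.

\medskip
\textbf{Step 1}\quad\emph{Removing the fast terms.}
Use the complement $(\kappa^s)^*N_\infty$, and put $f_\nu(t)=\cF_\nu(d\kappa^s\ell(t))$. By (\ref{fastexp}),
$$\cF(t)=f_0(t)+\sum_{\nu>0}e^{i\nu t}f_\nu(t)+O(\ep^9).$$
Up to $O(\ep^9)$ with four derivatives, each $f_\nu$ with $\nu>0$ is an exponential polynomial with frequencies
$O(\tau)$. Indeed, if $\tau\geq\sqrt\ep$, then $\psi=h$ and $u_\ep^s=u^s$ near the orbit, and we expand $\kappa^s$ in
powers of $\ep^2$. If $\tau\leq\sqrt\ep$, then $f_\nu^{(j)}=O(\tau^{j-4})$, and we use a Taylor polynomial in $t$ of
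high degree.

Let $g$ be an even Schwartz function with $0\leq g\leq1$, $g(0)=1$, and Fourier support small compared with all
the $\nu>0$ above. Put
$$w=\big(1-(1-g)^2\big)\chi(\ep|t|).$$
Then $0\leq w\leq1$ and $w=1+O(t^4)$. By (\ref{nodefect}), $\cD(we^{i\nu t}f_\nu)=O(\ep^9)$. Since $\im(w\cF)\geq0$,
we obtain
$$Q\geq\cD(w\cF)=\cD(wf_0)+O(\ep^9).$$

Put $I=\im f_0\geq0$, and expand it at $0$ with a fourth order remainder. The finite parts of $\int w/t^4$ and
$\int w/t^2$ equal $\int(w-1)/t^4$ and $\int(w-1)/t^2$. They are negative and bounded away from $0$. So $I(0)$ and
$I''(0)$ enter $\cD(wf_0)$ with positive coefficients. Replace $I''(0)$ by a second difference quotient with a large
fixed step $t_0$. With $I_*=I(-t_0)+I(0)+I(t_0)$, we get
\begin{equation}\label{step1}
6Q\geq\re f_0'''(0)+cI_*-C\sup_{|t|\leq2/\ep}\frac{|I^{(4)}(t)|}{(1+|t|)^l}-O(\ep^9)
\end{equation}
for any fixed $l$.

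\medskip
\textbf{Step 2}\quad\emph{Expanding the slow term.}
We have $\partial_c^j\partial_{y,z}^lu_\ep^s=O(\tau^{2-j})$. So $d\kappa^s$ adds $\ep^2(\partial_c^2u_\ep^s)P$ to $Y$.
Its other deviations from the identity are $O(\ep^2\tau)$, and those from $(Y,\Xi)$ to $(\Xi,P)$ are $O(\ep^2\tau^2)$.
Hence (\ref{F0}) gives
$$f_0=\langle Y,P\rangle+i|\Xi|_c^2
+\ep^2\big(\mathcal{S}(M,M)+\partial_c^2u_\ep^s(P,P)+\mathcal{E}(\ell,\ell)\big).$$
The coefficients of the quadratic form $\mathcal{E}$ are $O(\tau)$ in the terms containing $P$, and $O(\tau^2)$ in the
others. By (\ref{base}), each time derivative of a coefficient in the last bracket gains a factor $\tau$. The
coefficients of $|\cdot|_c^2$ have first derivative $O(\eta)$, second derivative $O(\eta^2)$, and higher derivatives
$o(\eta^2)$.

Apply the Leibniz rule and Lemma \ref{ode}. In $\re f_0'''(0)$ we keep $\cK$ and the two terms in which all
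derivatives fall on $\mathcal{S}$ or on $\partial_c^2u^s_\ep$. Every other term, and every term of $I^{(4)}$, is bounded by
$$C\ep^2\big(\tau^4+\tau^2(\eta+\se)+\eta^2+\se^2\big)+o(\Lambda+\eta^2+\se^2),$$
which is $o(\Lambda+\se^2)$ by (\ref{scales}). Since $\re\mathcal{S}(P,P)=O(\ep)$, the $\mathcal{S}$-term is
$O(\Lambda(\ep+|\Xi_0|))$. Put
$$\mathcal{U}=\ep^2\Big(\frac{d^3}{dt^3}\partial_c^2u_\ep^s\Big)\Big|_{t=0}(P_0,P_0)=O(\Lambda).$$
Then (\ref{step1}) becomes
\begin{equation}\label{step2}
0\geq\cK+\mathcal{U}+cI_*-C\Lambda|\Xi_0|-o(\Lambda+\se^2).
\end{equation}

\medskip
\textbf{Step 3}\quad\emph{The limit of the test fields.}
Let hats denote the components of $d\kappa^s\ell$. Completing the square in (\ref{F0}), we have
$$I=|\hat\Xi-\ep^2\mathsf{T}\hat P|_\ep^2+\ep^2\cP_\ep(\hat P,\hat P).$$
Here $|\cdot|_\ep$ is uniformly positive definite, $\mathsf{T}$ is smooth, and $\cP_\ep=\cP+O(\ep)$ is smooth and
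non-negative. Evaluating the first term at $0$ and $t_0$ gives
$$|\Xi_0|\leq C\sqrt{I_*}+O(\ep^2),\qquad|\Xi_1|\leq C\sqrt{I_*}+O(\ep^2\tau)+o(\eta+\se).$$
Combining this with (\ref{scales}), (\ref{Klower}) and (\ref{step2}), we find $\se^2+I_*=O(\Lambda)$. So $\Xi_0\to0$, and we
may assume that $P_0$ converges to a unit vector $P$. Now (\ref{step2}) reads
\begin{equation}\label{step3}
\cK+\mathcal{U}\leq o(\Lambda).
\end{equation}

Moreover $\cP_\ep(\hat P,\hat P)=O(\tau^3)$ at $t=0,\pm t_0$. Thus $\cP_m(P,P)=0$. By (\ref{Pdetect}) and Proposition
\ref{choice}(1), $(m,P)\in\mathcal{Z}_0$. In particular $\beta'=1$ near $m$.

Suppose $|q|\geq2a\zeta$. Then $|\dot y|$ is comparable to $\tau$, and we may assume $\dot y/|\dot y|\to\xi$. Put
$f(t)=\cP_{e^{t\xi}m}(P,P)$. We have $\hat P'=o(\tau)$ and $\hat P''=o(\tau^2)$. So by (\ref{base}), the second difference of
$\cP_\ep(\hat P,\hat P)$ is $t_0^2|\dot y|^2f''(0)+o(\tau^2)$. As it is $O(\tau^3)$, we get $f''(0)=0$. Since $f\geq0$, it
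follows that $f(t)=O(t^4)$.

\medskip
\textbf{Step 4}\quad\emph{The contradiction.}
By (\ref{base}), only differentiation in $y$ contributes to $\mathcal{U}$, up to $o(\Lambda)$. The weight components of
$\partial_c^2u_\ep^s$ are bounded independently of $a$ and $\delta$, by scaling. So in all cases
\begin{equation}\label{Uweak}
|\mathcal{U}|\leq C_2\ep^2|q|^3+o(\Lambda),
\end{equation}
with $C_2$ independent of $a$ and $\delta$.

Suppose again that $|q|\geq2a\zeta$. If $|\lambda(\xi)|>\theta$, then the $\lambda$-component of $\partial_c^2u_\ep^s$ tends to
$i\sgn(\lambda(\xi))\cP_\lambda$. Otherwise it is $O(\theta^{-2})$, and three derivatives contribute a factor
$O(\theta^3|\dot y|^3)$. Therefore
$$\mathcal{U}=\ep^2|\dot y|^3\Big(\sum_\lambda|\lambda(\xi)|^3\cP_\lambda(P,P)+O(\theta)+o(1)\Big).$$
The constant in $O(\theta)$ depends only on $h$ and $\cP$, because of our bounds on $D^2h_\zeta$ and $D^3h_\zeta$. Since
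$f(t)=O(t^4)$, the sum equals $\frac6\pi\int f/t^4$, which is at least $c_1$ by (\ref{c1}). So if $\theta$ was chosen small
enough,
\begin{equation}\label{Ustrong}
\mathcal{U}\geq c_3\ep^2|q|^3\qquad\mbox{when }|q|\geq2a\zeta,
\end{equation}
with $c_3>0$ independent of $a$ and $\delta$.

We now specify $\delta$, and then $a$, by the conditions
$$C_1\delta<c_3\Big(\frac{a_0}{1+a_0}\Big)^3,\qquad2a<a_0,\qquad8C_2a^3<c_2\delta.$$
After passing to a subsequence, there are two cases.

\medskip
\textbf{Case 1}\quad $|q|\geq a_0\zeta$. Then $|q|\geq a_0\tau/(1+a_0)$. By (\ref{scales}), (\ref{Klower}) and (\ref{Ustrong}),
$$\cK+\mathcal{U}\geq\Big(c_3\Big(\frac{a_0}{1+a_0}\Big)^3-C_1\delta\Big)\Lambda.$$
This contradicts (\ref{step3}).

\medskip
\textbf{Case 2}\quad $|q|\leq a_0\zeta$. Then $\Lambda=O(\zeta^4)$. Use Lemma \ref{trap}, together with (\ref{Ustrong}) if
$|q|\geq2a\zeta$ and (\ref{Uweak}) otherwise. We get
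$$\cK+\mathcal{U}\geq\big(c_2-8C_2a^3/\delta-o(1)\big)\zeta^4.$$
This also contradicts (\ref{step3}).

\medskip
The claim is proved. By Lemma \ref{criterion}, for small $\ep$ the Hamiltonian $H_\ep\circ\kappa_\ep^{-1}$ is dual to a Finsler
metric of positive flag curvature on $G$. It converges uniformly to $H$ on $\{|p|=1\}$ as $\ep\to0$. We were free to take
$W_L$, $W_R$, $R-1$ and $H_0-R|p|$ as small as we wished. This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{Ag} R. M. Aguilar, Higher order Schwarzians for geodesic flows, moment sequences, and the radius of adapted
complexifications, arXiv:1103.5305.
\bibitem{AD} J. C. \'Alvarez Paiva and C. E. Dur\'an, Geometric invariants of fanning curves, arXiv:math/0502481.
\bibitem{BCS} D. Bao, S. S. Chern and Z. Shen, An Introduction to Riemann--Finsler Geometry, Springer, 2000.
\bibitem{BH} S. Brendle and P. K. Hung, A metric on $S^2\times S^2$ with positive sectional curvature, arXiv:2608.19068.
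\bibitem{Da} J. Dadok, On the $C^\infty$ Chevalley's theorem, Adv. Math. 44 (1982), 121--131.
\bibitem{DV} C. Dur\'an and H. Vit\'orio, Moving planes, Jacobi curves and the dynamical approach to Finsler geometry,
arXiv:1701.01705.
\bibitem{Go} N. Gouda, Magnetic flows of Anosov type, T\^ohoku Math. J. 49 (1997), 165--183.
\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, A metric with positive sectional curvature on $S^3\times S^3$, arXiv:2609.11980.
\bibitem{Ka} A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, Math. USSR Izv. 7 (1973), 535--571.
\bibitem{Ko} B. Kostant, On convexity, the Weyl group and the Iwasawa decomposition, Ann. Sci. \'Ecole Norm. Sup. 6 (1973),
413--455.
\bibitem{LS} L. Lempert and R. Sz\H{o}ke, Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex
structures on the tangent bundle of Riemannian manifolds, Math. Ann. 290 (1991), 689--712.
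\bibitem{LP} X. Li and P. Petersen, Positive sectional curvature on products of spheres with Riemannian submersions onto both
factors, arXiv:2612.08416.
\bibitem{LPW} Li, Petersen and Wulle, Positive sectional curvature on $S^{15}\times S^{15}$, arXiv:2612.38491.
\bibitem{LX} K. Liu and H. Xu, Positive sectional curvature on $S^2\times S^3\times S^2$, arXiv:2612.19579.
\bibitem{PS} A. Pressley and G. Segal, Loop Groups, Oxford University Press, 1986.
\bibitem{X} M. Xu, Examples of flag-wise positively curved spaces, Differential Geom. Appl. 52 (2017), 42--50.
\bibitem{XD} M. Xu and S. Deng, Homogeneous Finsler spaces and the flag-wise positively curved condition, arXiv:1604.07695.
\bibitem{XDHH} M. Xu, S. Deng, L. Huang and Z. Hu, Even dimensional homogeneous Finsler spaces with positive flag curvature,
arXiv:1407.3582.
\end{thebibliography}
\end{document}
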